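\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\setlist[enumerate,1]{label=\textup{(\alph*)},leftmargin=*}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\NS}{\mathrm{NS}}
\DeclareMathOperator{\Hom}{Hom}
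\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\renewcommand{\Re}{\operatorname{Re}}

\title[Generalized BG inequalities on K\"ahler manifolds]{Generalized Bogomolov--Gieseker inequalities\\ on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F08 (Primary); 32J27, 53C07 (Secondary)}
\keywords{Tilt-stability, K\"ahler manifolds, Hermitian--Einstein metrics, Clifford inequalities}

\begin{document}

\begin{abstract}
We prove an upper bound of Bayer--Macr\`i--Toda type for the third Chern character of tilt-semistable objects on every compact K\"ahler threefold, with respect to every K\"ahler class. It follows from a Clifford inequality for tilt-semistable objects, which holds on compact K\"ahler manifolds of any dimension. The main ingredient is a rank-independent estimate for sections of Hermitian--Einstein sheaves of small slope. No ample divisor and no reduction modulo $p$ is used.

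On Ricci-flat threefolds the constant depends only on the diameter and the tilt parameter. We also show that the double-tilt construction gives Bridgeland stability conditions for a dense set of K\"ahler classes.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Bogomolov--Gieseker inequality holds for every K\"ahler class on every compact K\"ahler manifold, because stable sheaves carry Hermitian--Einstein metrics \cite{UY,BS}. In order to construct stability conditions \cite{Bri07} on threefolds, Bayer, Macr\`i and Toda conjectured a companion inequality for $\ch_3$ of tilt-semistable objects \cite{BMT,BMS}. Their conjecture needs a correction term \cite{Sch17,BMSZ}. After stability conditions were constructed on all projective varieties \cite{Li26,LLL}, Cheng and Feyzbakhsh obtained a weak form of the inequality \cite{CF}. Li, Liu, Perry and Zhao then proved the corrected conjecture for all polarized smooth projective varieties in characteristic zero \cite{LLPZ}.

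These proofs are projective in an essential way. They restrict stability conditions from a projective space, and \cite{LLPZ} also uses the Frobenius morphism. A K\"ahler threefold may contain no divisor at all, and a non-algebraic one has no reduction modulo $p$. In this paper we show that the bound on $\ch_3$, in the linear form needed for stability conditions, is nevertheless a theorem of K\"ahler geometry. Like the classical inequality, it comes from Hermitian--Einstein metrics.

\subsection{Main theorem}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n\ge2$. For $E\in\Db(X)$ put
\[
r(E)=\ch_0(E),\qquad d(E)=\frac{\omega^{n-1}.\ch_1(E)}{\omega^n},\qquad e(E)=\frac{\omega^{n-2}.\ch_2(E)}{\omega^n},
\]
and $\mu=d/r$, $d_t=d-tr$. For $B\in H^{1,1}(X,\RR)$ write $\ch^B=e^{-B}\ch$ and $\beta=\mu(B)=\omega^{n-1}.B/\omega^n$. Given $\alpha>0$, the tilt-slope is
\[
\nu_{\alpha,B}=\frac{\ell}{d_\beta},\qquad\text{where}\qquad
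\ell=\frac{\omega^{n-2}.\ch_2^B}{\omega^n}-\frac{\alpha^2}{2}\,r .
\]
It is defined on the tilt of $\Coh(X)$ at the slope $\beta$; see Section~\ref{sec:tilt}.

\begin{theorem}\label{thm:main}
Let $(X,\omega)$ be a compact K\"ahler threefold. There is $\alpha_0>0$, and for every $\alpha_1$ there is a constant $\mathsf C=\mathsf C(X,\omega,\alpha_1)$, with the following property. Let $B=B_0+s\omega$ with $B_0\in\NS(X)_\RR$ and $s\in\RR$, and let $\alpha_0+|s|\le\alpha\le\alpha_1$. Then every $\nu_{\alpha,B}$-semistable object $E$ of slope zero satisfies
\[
\ch_3^B(E)\le \mathsf C\,\omega^2.\ch_1^B(E).
\]
\end{theorem}

The manifold need not be algebraic, and no rationality is assumed of $\omega$. The theorem is deduced from the following Clifford inequality, valid in all dimensions.

\begin{theorem}\label{thm:clifford}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\geq2$, let $B\in H^{1,1}(X,\RR)$, and let $\alpha>|\beta|$. There is a constant $C$ such that every $\nu_{\alpha,B}$-semistable object $E$ of slope zero satisfies
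\[
\dim\Hom(\cO_X,E)+\dim\Hom(E,\cO_X[1])\le C\,d_\beta(E).
\]
The constant is locally uniform in $(\alpha,B)$. If $B=\beta\omega$, it depends only on $n$, $\alpha$, $\beta$, a lower bound for the Ricci curvature, and an upper bound for the diameter.
\end{theorem}

Its source is a strengthening of the Bogomolov--Gieseker inequality for sheaves of small positive slope with many sections.

\begin{theorem}\label{thm:HE}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\ge2$ with $\Ric\ge-k\omega$ and diameter at most $D$, and let $b>0$. There are $c,C>0$, depending only on $n,k,D,b$, such that every $\mu$-semistable torsion-free sheaf $Q$ of slope $0<\mu\le b$ satisfies $h^0(Q)\le r(Q)+Cd(Q)$ and
\begin{equation}\label{eq:HE}
h^0(Q)+e(Q)\le r(Q)+\Bigl(C-c\,\mu^{-\frac1{2n+1}}\Bigr)d(Q).
\end{equation}
\end{theorem}

Theorem~\ref{thm:main} falls short of a full K\"ahler version of \cite[Theorem 1.1]{LLPZ} in three ways. We do not obtain the sharp coefficient $\alpha^2/6$. We need $\alpha$ to be large compared with $s$. And we bound $\ch_3$ only in dimension three. The last two restrictions arise because we test $E$ against holomorphic line bundles, whose classes need not come close to the line $\RR\omega$.

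\subsection{Applications}
The constants in Theorem~\ref{thm:HE} are Riemannian. For Ricci-flat metrics this gives a bound that is uniform in the manifold, its complex structure and its K\"ahler class.

\begin{corollary}\label{cor:CY}
For all $D,\alpha>0$ there is a constant $C(D,\alpha)$ with the following property. If $(X,\omega)$ is a compact Ricci-flat K\"ahler threefold of diameter at most $D$, then every $\nu_{\alpha,0}$-semistable object $E$ of slope zero satisfies
\[
\ch_3(E)+\frac{c_2(X).\ch_1(E)}{12}\le C(D,\alpha)\,\frac{\omega^2.\ch_1(E)}{\omega^3}.
\]
\end{corollary}

The second application is the one for which the inequality was proposed. Call a K\"ahler class on a threefold \emph{Hodge-rational} if it pairs rationally with every class in $H^4(X,\QQ)\cap H^{2,2}(X)$. Such classes are dense in the K\"ahler cone, since $H^{1,1}(X,\RR)$ is dual to $H^{2,2}(X,\RR)$.

\begin{theorem}\label{thm:stab}
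Let $\omega$ be a Hodge-rational K\"ahler class on a compact K\"ahler threefold $X$. Let $B\in\NS(X)_\QQ$, and let $\alpha\ge\alpha_0+1$ satisfy $\alpha^2\omega^3\in\QQ$. For all sufficiently large $a$, the central charge
\[
Z=-\ch_3^B+a\,d_\beta+\mathfrak i\,\ell
\]
and the double-tilted heart of \cite{BMT} form a stability condition on $\Db(X)$. It has the support property with respect to $(\ch_0,\ch_1,\omega.\ch_2,\ch_3^B)$, and all skyscraper sheaves are stable of phase $1$.
\end{theorem}

\subsection{Outline of the proof}
Theorem~\ref{thm:main} follows from Theorem~\ref{thm:clifford} by Riemann--Roch and Serre duality. To prove Theorem~\ref{thm:clifford}, let $I\subset E$ be the subobject generated by a space $W$ of sections. The kernel of $W\otimes\cO_X\to I$ is a torsion-free sheaf, and the semistability of $E$ bounds its $\ch_2$ from below. By Theorem~\ref{thm:HE}, its Harder--Narasimhan factors of small slope carry only a small part of its degree. From them we construct a subspace of $W$, of controlled codimension, that generates a subobject at most half as large as $I$. Repeating this step gives a geometric series.

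For Theorem~\ref{thm:HE} we study the Hermitian form $s\mapsto|\nabla s(x)|^2$ on $H^0(Q)$, as a function of $x\in X$. Its average is a scalar of order $\mu$. If $Q$ has almost as many sections as its rank, a definite part of its trace is carried, at a typical point, by a subspace of small dimension. The form must therefore vary rapidly with $x$. The Bochner formula converts this variation into curvature.

\begin{remark}
Bounding sections by means of the evaluation map and tilt-stability is a known technique \cite{Bay18,FL}. The passage from a strong Bogomolov--Gieseker inequality at small slopes to a bound on $\ch_3$, through Riemann--Roch, is due to Li \cite{Li19} and was developed in \cite{FKLR}. There the strong inequality comes from the Brill--Noether theory of curves in $X$. Estimating a space of sections by a mean value inequality goes back to P.~Li \cite{LiP}. Sections~\ref{sec:tilt} and~\ref{sec:stab} adapt arguments of \cite{Bri08,BMT,BMS}; we give proofs because those papers assume projectivity.
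\end{remark}

\subsection{Notation}
Manifolds are connected. We write $\Db(X)$ for the derived category of bounded complexes of $\cO_X$-modules with coherent cohomology, and $\cH^i(E)$ for the cohomology sheaves of $E$. Chern characters are taken in rational cohomology \cite{AH}. We use Riemann--Roch \cite{OTT} and Serre duality \cite{RR} for $\Db(X)$. We fix a norm $\|\cdot\|$ on $H^*(X,\RR)$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Related work}
The manuscript \cite{OAI} proves a tilt inequality at large volume on smooth projective threefolds. According to \cite{LLPZ}, it also uses Hermitian--Einstein metrics, together with Frobenius and the existence theorem of \cite{Li26}; we have seen only its abstract. Singular projective schemes are treated in \cite{LM} and twisted derived categories in \cite{ZLi}. Stability conditions on generic non-algebraic K3 surfaces and complex tori were studied in \cite{HMS,Mei}. We use none of these results, nor those of \cite{Li26,LLL,LLPZ}.

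\section{Tilt-stability on K\"ahler manifolds}\label{sec:tilt}

In this section $(X,\omega)$ is a compact K\"ahler manifold of dimension $n\ge2$, $B\in H^{1,1}(X,\RR)$, and $\alpha>0$. Constants depend on these data, locally uniformly in $(\alpha,B)$.

\subsection{Slope-stability}
The category $\Coh(X)$ is Noetherian, and $\mu$-stability has Harder--Narasimhan (HN) and Jordan--H\"older filtrations \cite[Chapter V]{Kob}. Torsion sheaves have slope $+\infty$, and $\mu^\pm$ denote the extreme HN slopes. An effective divisor $Y$ satisfies
\begin{equation}\label{eq:effective}
\|[Y]\|\le C\,\omega^{n-1}.Y,
\end{equation}
because every smooth $(n-1,n-1)$-form is dominated by a multiple of $\omega^{n-1}$. In particular, the degrees of nonzero effective divisors are bounded away from zero.

Let $G$ be $\mu$-semistable and torsion-free. Write $\ch_1^B(G)=r(G)\bigl((\mu(G)-\beta)\omega+\eta\bigr)$ with $\eta$ primitive. By the Hodge index theorem, $|\eta|^2=-\omega^{n-2}.\eta^2/\omega^n$ defines a norm on primitive classes. The Bogomolov--Gieseker inequality \cite{BS} reads
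\begin{equation}\label{eq:BG}
2\ell(G)\le r(G)\bigl((\mu(G)-\beta)^2-\alpha^2-|\eta|^2\bigr).
\end{equation}

\begin{lemma}\label{lem:trivial}
Let $W$ be a finite-dimensional vector space and $N\subset W\otimes\cO_X$ a coherent subsheaf. Then $-\ch_1(N)$ is effective or zero. If $d(N)\geq0$, there is a subspace $W_0\subset W$ such that $N\subset W_0\otimes\cO_X$, with quotient supported in codimension at least two.
\end{lemma}

\begin{proof}
The Pl\"ucker coordinates of $N$ are sections of $\det(N)^{-1}$, not all zero. If $d(N)\ge0$, a nonzero one has no zeros. Then $\det N$ is trivial and the coordinates are constant, so they define $W_0$. The quotient is a torsion sheaf of degree zero.
\end{proof}

\subsection{Tilt-stability}
For $t\in\RR$ let $\cT_t$ consist of the sheaves with $\mu^->t$, and $\cF_t$ of those with $\mu^+\le t$. The tilt $\cA_t=\langle\cF_t[1],\cT_t\rangle$ is the heart of a bounded t-structure, and $d_t\ge0$ on it. An object $E\in\cA_t$ has $d_t(E)=0$ exactly when $\cH^0(E)$ is supported in codimension at least two and $\cH^{-1}(E)$ is zero or $\mu$-semistable of slope $t$. For $t=\beta$ such an object satisfies
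\begin{equation}\label{eq:infinite}
\ell(E)\ge e(\cH^0(E))+\tfrac12\,r(\cH^{-1}(E))\,(\alpha^2+|\eta|^2)\ge0,
\end{equation}
where $\eta$ is the class attached to $\cH^{-1}(E)$. If also $\ell(E)=0$, it is a sheaf supported in codimension at least three.

\begin{definition}
For $\nu\in\RR$ put $\ell_\nu=\ell-\nu d_\beta$. A nonzero object $E\in\cA_\beta$ is \emph{$\nu_{\alpha,B}$-semistable of slope $\nu$} if $\ell_\nu(E)=0$, and every nonzero subobject $A\subset E$ has $d_\beta(A)>0$ and $\ell_\nu(A)\le0$. Nonzero objects with $d_\beta=0$ are called semistable of slope $+\infty$.
\end{definition}

This agrees with the definition in \cite{BMS,LLPZ}. The next lemma is the nested wall property.

\begin{lemma}\label{lem:wall}
Let $E$ be $\nu_{\alpha,B}$-semistable of slope $\nu\in\RR$, and put $t_\pm=\beta+\nu\pm\sqrt{\alpha^2+\nu^2}$.
\begin{enumerate}
\item We have $\mu^+(\cH^{-1}(E))\le t_-$ and $\mu^-(\cH^0(E))\ge t_+$.
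\item $\Hom(T,E)=0$ for every sheaf $T$ supported in codimension at least two.
\item Let $t_-<t<t_+$. Then $E\in\cA_t$, and every nonzero subobject $A\subset E$ in $\cA_t$ has $d_t(A)>0$ and $\ell_\nu(A)\le0$.
\end{enumerate}
In particular, $E$ is semistable of slope zero for the parameters $(\sqrt{\alpha^2+\nu^2},B+\nu\omega)$.
\end{lemma}

\begin{proof}
By \eqref{eq:BG}, a $\mu$-semistable torsion-free sheaf satisfies
\begin{equation}\label{eq:BGwall}
2\ell_\nu(G)\le r(G)(\mu(G)-t_-)(\mu(G)-t_+).
\end{equation}
The first HN factor $U$ of $\cH^{-1}(E)$ gives a subobject $U[1]$ of $E$, and the last HN factor of $\cH^0(E)$ is a quotient of $E$. Both sheaves have $\ell_\nu\ge0$. As $t_-<\beta<t_+$, this proves (a). The image in $\cA_\beta$ of a map $T\to E$ has $d_\beta=0$, which proves (b).

By (a) we have $E\in\cA_t$, and a subobject with $d_t=0$ is a sheaf supported in codimension at least two. It vanishes by (b). It remains to bound $\ell_\nu(A)$.

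Suppose $t<\beta$. Let $A''$ be the largest quotient of $\cH^0(A)$ in $\cF_\beta$, and let $A'$ be the kernel of $A\to A''$ in $\cA_t$. The slopes of $A''$ lie in $(t,\beta]$, so $\ell_\nu(A'')\le0$ by \eqref{eq:BGwall}. The object $A'$ lies in $\cA_\beta$, and the cone of $A'\to E$ lies in $\cA_t\subset\langle\cA_\beta,\cA_\beta[-1]\rangle$. So $A'\to E$ is injective in $\cA_\beta$, and $\ell_\nu(A')\le0$.

Suppose $t>\beta$, and put $R=E/A$. Let $U$ be the largest subsheaf of $\cH^{-1}(R)$ in $\cT_\beta$, and put $R'=R/U[1]$. Again $\ell_\nu(U)\le0$ and $R'\in\cA_\beta$. The fibre of $E\to R'$ lies in $\cA_t\subset\langle\cA_\beta[1],\cA_\beta\rangle$, so this map is surjective in $\cA_\beta$. Hence $-\ell_\nu(A)=\ell_\nu(R')-\ell_\nu(U)\ge0$.

For the last assertion take $t=\beta+\nu$, and note that $\ell_\nu$ is the function $\ell$ of the new parameters.
\end{proof}

\subsection{Bounding the first Chern class}

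\begin{lemma}\label{lem:abel}
Let $\nu\in\RR$, and let $G$ be a coherent sheaf of one of the following kinds.
\begin{enumerate}
\item $G\in\cF_\beta$, and $\ell_\nu(U)\ge0$ for every step $U$ of its HN filtration.
\item $G\in\cT_\beta$, and $\ell_\nu(G/U)\ge0$ for every step $U$ of its HN filtration.
\end{enumerate}
Then $r(G)+\|\ch_1(G)\|\le C(1+|\nu|)\,|d_\beta(G)|$, with $C$ independent of $\nu$.
\end{lemma}

\begin{proof}
Number the torsion-free HN factors $G_j$ so that $y_j=|\mu(G_j)-\beta|$ increases, and let $r_j,\eta_j$ be their ranks and primitive classes. The hypothesis and \eqref{eq:BG} give, for every $i$,
\[
\sum_{j\le i}r_j(\alpha^2+|\eta_j|^2)\le\sum_{j\le i}r_j(y_j^2+2|\nu|y_j).
\]
Summation by parts with the decreasing weights $(1+y_j)^{-1}$ yields
\[
\sum_jr_j\frac{\alpha^2+|\eta_j|^2}{1+y_j}\le(1+2|\nu|)\sum_jr_jy_j .
\]
Treating $y\le1$ and $y\geq1$ separately, one sees that $1+y+|\eta|\le C\bigl(y+\frac{\alpha^2+|\eta|^2}{1+y}\bigr)$. Since $\sum r_jy_j\le|d_\beta(G)|$, this bounds the torsion-free part. The torsion part is bounded by \eqref{eq:effective}.
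\end{proof}

\begin{corollary}\label{cor:support}
Every $\nu_{\alpha,B}$-semistable object $E$, of any slope, satisfies
\[
|r(E)|+\|\ch_1(E)\|+|e(E)|\le C\bigl(d_\beta(E)+|\ell(E)|\bigr).
\]
\end{corollary}

\begin{proof}
For finite slope, apply Lemma~\ref{lem:abel} to $\cH^{-1}(E)$ and $\cH^0(E)$. For slope $+\infty$, use \eqref{eq:infinite}. This bounds $r$ and $\ch_1$. The difference $e-\ell$ is linear in these.
\end{proof}

\section{Hermitian--Einstein estimates}\label{sec:HE}

In this section we prove Theorem~\ref{thm:HE}. The constants $c,C$ depend only on $n,k,D,b$. Integrals are taken against the probability measure proportional to $\omega^n$. We compute at the centre of normal coordinates, where $\omega=\mathfrak i\sum dz^j\wedge d\bar z^j$ and $\Delta=\sum\partial_j\partial_{\bar j}$.

\subsection{Analytic inputs}
We use three known facts.

\smallskip
\emph{Poincar\'e inequality.} For $0<\rho\le b^{1/(2n+1)}$, the manifold $X$ is covered by balls $B_i$ of radius $\rho$ and measure at least $c\rho^{2n}$, such that
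\begin{equation}\label{eq:poincare}
\sum_i\int_{B_i}\|f-f_{B_i}\|\le C\rho\int_X\|df\|.
\end{equation}
Here $f$ is any $W^{1,1}$ function with values in a finite-dimensional normed space, and $f_{B_i}$ is its average on $B_i$. Take the centres to be a maximal $\rho$-separated set. The volume and overlap bounds follow from the Bishop--Gromov inequality. The estimate on each ball follows from the segment inequality \cite[Theorem 2.11]{CC}, applied to the function $\|df\|$. In particular, $C$ does not depend on the normed space.

\smallskip
\emph{Mean value inequality.} Let $0\le\lambda\le2\pi nb$. If $u\ge0$ is bounded and $\Delta u\ge-\lambda u$ as distributions, then
\begin{equation}\label{eq:meanvalue}
\operatorname{ess\,sup} u\le(1+C\lambda)\int u.
\end{equation}
Indeed, $u\le e^\lambda e^{\Delta}u\le C\int u$ by the heat kernel bound of \cite{LY}. The Green function $G$ of $-\Delta$ satisfies $G\ge-C$ \cite[\S3]{BM}. Hence $u(x)=\int u+\int(G(x,\cdot)+C)(-\Delta u)\le\int u+C\lambda\int u$.

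\smallskip
\emph{The Bando--Siu theorem.} Let $Q$ be a $\mu$-stable reflexive sheaf of rank $r$ and slope $\mu$. It is locally free outside an analytic set $\Sigma$ of codimension at least three. By \cite{BS}, it has a Hermitian metric on $X\setminus\Sigma$ whose curvature $F_{j\bar l}=[\nabla_j,\nabla_{\bar l}]$ is square-integrable and satisfies
\[
\sum_jF_{j\bar j}=\lambda\cdot\mathrm{id},\qquad\lambda=2\pi n\mu .
\]
Holomorphic sections of $Q$ have bounded norm. The Chern--Weil formula holds for this metric \cite{BS,SW}:
\begin{equation}\label{eq:CW}
\int|F|^2=r\lambda^2-8\pi^2n(n-1)\,e(Q),\qquad |F|^2=\sum_{j,l}\tr(F_{j\bar l}^*F_{j\bar l}).
\end{equation}

\subsection{The evaluation map}
Let $Q$ be as above with $0<\mu\le b$. Give $V=H^0(Q)$ the $L^2$ inner product, and put $h=\dim V$. Let $S\colon V\otimes\cO_X\to Q$ be the evaluation map, and let
\[
A=\nabla S\colon V\otimes\cO_X\to Q\otimes\Omega_X^{1,0},
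\]
with components $A_j=\nabla_jS$. On $X\setminus\Sigma$ we have the positive semidefinite endomorphisms
\[
H=S^*S\ \text{ and }\ T=A^*A\ \text{ of }V,\qquad P=SS^*\ \text{ of }Q.
\]
Note that $\int H=\mathrm{id}_V$. We write $|\cdot|$ for the Hilbert--Schmidt norm and $\|\cdot\|_1$ for the trace norm.

\begin{lemma}\label{lem:evaluation}
There is a number $\kappa=1+C\mu$ for which the following hold.
\begin{enumerate}
\item $\int T=\lambda\cdot\mathrm{id}_V$.
\item $H\le\kappa$ and $P\le\kappa$ at every point. In particular $h\le\kappa r$.
\item $T\in W^{1,1}(X)$, and $\int\|dT\|_1\le C\bigl(d(Q)+\int|F|^2\bigr)$.
\item $\kappa\lambda h\le\int\tr\bigl(((\kappa-P)\otimes1)AA^*\bigr)+\int\tr\bigl((\kappa-H)T\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $S$ is holomorphic, on $X\setminus\Sigma$ we have
\begin{equation}\label{eq:identities}
\nabla_{\bar l}A_j=-F_{j\bar l}S,\qquad\partial_jH=S^*A_j,\qquad\Delta H=T-\lambda H.
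\end{equation}
The $\sigma$-neighbourhood $N_\sigma$ of $\Sigma$ has measure $O(\sigma^6)$. Choose smooth cutoffs $0\le\chi_\sigma\le1$ that vanish on $N_\sigma$ and equal $1$ outside $N_{2\sigma}$, with $|d\chi_\sigma|=O(\sigma^{-1})$ and $|\Delta\chi_\sigma|=O(\sigma^{-2})$. The constants in $O(\cdot)$ may depend on $Q$; they disappear in the limit $\sigma\to0$.

Since $H$ is bounded, testing against $\chi_\sigma$ shows that $T$ is integrable. Testing against $\chi_\sigma\varphi$ for smooth $\varphi$ then shows that $\Delta H=T-\lambda H$ holds as distributions on $X$. Integrating gives (a). Testing against $1-\chi_{2\sigma}$ gives
\begin{equation}\label{eq:tube}
\int_{N_{2\sigma}}|A|^2=O(\sigma^4).
\end{equation}

For $s\in V$ of norm one, \eqref{eq:meanvalue} applies to $u=\langle Hs,s\rangle$ and gives $H\le\kappa$. The endomorphisms $H$ and $P$ have the same nonzero eigenvalues, and $h=\int\tr P$. This proves (b).

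Let $\nabla=\nabla'+\nabla''$ be the decomposition by type. For a section $\phi$ of $V^*\otimes Q\otimes\Omega_X^{1,0}$ with compact support in $X\setminus\Sigma$, the Bochner formula gives
\[
\int|\nabla'\phi|^2=\int|\nabla''\phi|^2+\int\langle(\lambda-\Ric)\phi,\phi\rangle\le\int|\nabla''\phi|^2+C\int|\phi|^2 .
\]
Take $\phi=\chi_\sigma A$. By \eqref{eq:tube} we have $\int|d\chi_\sigma|^2|A|^2\to0$. By \eqref{eq:identities} and (b) we have $|\nabla''A|^2\le\kappa|F|^2$. Also $\int|A|^2=\lambda h\le Cd(Q)$. Therefore
\[
\int\bigl(|A|^2+|\nabla A|^2\bigr)\le C\Bigl(d(Q)+\int|F|^2\Bigr).
\]
The trace norm of a product is at most the product of the Hilbert--Schmidt norms, so $\|dT\|_1\le C|A||\nabla A|$. Finally $\int|d\chi_\sigma|\,\|T\|_1\to0$ by \eqref{eq:tube}, so $dT$ is the distributional derivative on $X$. This proves (c).

For (d) we integrate by parts. The cutoff error tends to zero because $H$ is bounded and $dH\in L^2$. Using \eqref{eq:identities} and $0\le H\le\kappa$, we get
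\[
\int\sum_j\tr(A_j^*PA_j)=\int\sum_j|\partial_jH|^2=\int\tr\bigl((\kappa-H)\Delta H\bigr)\le\int\tr\bigl((\kappa-H)T\bigr).
\]
Add $\int\sum_j\tr(A_j^*(\kappa-P)A_j)$ to both sides. The left side becomes $\kappa\int\tr T=\kappa\lambda h$.
\end{proof}

\subsection{The estimate at small slopes}

\begin{proof}[Proof of Theorem~\ref{thm:HE}]
The quantity $h^0$ is subadditive along a Jordan--H\"older filtration, and $r,d,e$ are additive. Passing to the double dual preserves $r,d$ and does not decrease $h^0$ or $e$. So we may assume that $Q$ is stable and reflexive. The bound $h\le r+Cd(Q)$ is Lemma~\ref{lem:evaluation}(b).

For a Hermitian endomorphism $M$, let $M_+$ be its positive part. If $0\le Y\le\kappa$ and $\tau>0$, then
\[
\tr(YM)\le\tau\tr Y+\kappa\tr(M-\tau)_+ .
\]
Apply this to both terms in Lemma~\ref{lem:evaluation}(d). As $AA^*$ and $T$ have the same nonzero eigenvalues, we obtain
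\begin{equation}\label{eq:threshold}
\kappa\lambda h\le\tau\bigl(n(\kappa r-h)+(\kappa-1)h\bigr)+2\kappa\int\tr(T-\tau)_+ .
\end{equation}

Put $\rho=\mu^{1/(2n+1)}$ and take the balls $B_i$ of \eqref{eq:poincare}. Since $T\ge0$ and $\int T=\lambda\cdot\mathrm{id}_V$, every average $T_{B_i}$ is bounded above by the scalar
\[
\tau=c^{-1}\rho^{-2n}\lambda\le C\rho .
\]
Let $x\in B_i$, and let $\Pi$ project onto the positive eigenspaces of $T(x)-\tau$. Then
\[
\tr(T(x)-\tau)_+=\tr\bigl(\Pi(T(x)-\tau)\bigr)\le\tr\bigl(\Pi(T(x)-T_{B_i})\bigr)\le\|T(x)-T_{B_i}\|_1 .
\]
By \eqref{eq:poincare} for the trace norm and Lemma~\ref{lem:evaluation}(c),
\[
\int\tr(T-\tau)_+\le C\rho\Bigl(d(Q)+\int|F|^2\Bigr).
\]

Set $N=(\kappa r-h)+d(Q)+\int|F|^2$, a sum of three nonnegative terms. Since $(\kappa-1)h\le Cd(Q)$, inequality \eqref{eq:threshold} gives $\lambda h\le C\rho N$. Also $\lambda r\le\lambda h+\lambda(\kappa r-h)$ and $\lambda\le C\rho$. Hence $d(Q)\le C\rho N$. By \eqref{eq:CW} and $\kappa r=r+Cd(Q)$,
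\[
N\le C\Bigl((\kappa r-h)+d(Q)+\frac{\int|F|^2}{8\pi^2n(n-1)}\Bigr)\le C\bigl(r-h-e(Q)+Cd(Q)\bigr).
\]
Thus $c\rho^{-1}d(Q)\le r-h-e(Q)+Cd(Q)$, which is \eqref{eq:HE}.
\end{proof}

Summing over HN factors gives the form that we shall use.

\begin{corollary}\label{cor:small}
Let $Q$ be a torsion-free sheaf whose HN slopes lie in $(0,b]$. For $\delta>0$, let $Q_\delta$ be the largest quotient in its HN filtration with slopes at most $\delta$. Then $h^0(Q)\le r(Q)+Cd(Q)$ and
\[
d(Q_\delta)\le C\delta^{\frac1{2n+1}}\bigl(r(Q)-h^0(Q)-e(Q)+Cd(Q)\bigr),
\]
with $C$ independent of $\delta$.\qed
\end{corollary}

\section{The Clifford inequality}\label{sec:clifford}

In this section we prove Theorem~\ref{thm:clifford}. Let $E$ be semistable of slope zero, and put $\epsilon=(\alpha-|\beta|)/2$. By Lemma~\ref{lem:wall},
\begin{equation}\label{eq:gap}
\mu^+(\cH^{-1}(E))\le\beta-\alpha\le-2\epsilon,\qquad\mu^-(\cH^0(E))\ge\beta+\alpha\ge2\epsilon .
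\end{equation}
In particular $\alpha|r(E)|\le d_\beta(E)$, and so $d_{\pm\epsilon}(E)\le2d_\beta(E)$. We use Corollary~\ref{cor:small} with $b=\epsilon$. No constant below depends on $E$ or on the subspace $W$.

\subsection{Maps from the structure sheaf}
We work in $\cA_{-\epsilon}$, which contains $E$ and $\cO_X$. For a subspace $W\subset\Hom(\cO_X,E)$, let $I_W\subset E$ be the image of $W\otimes\cO_X\to E$, and put $m(W)=d_{-\epsilon}(I_W)$.

\begin{proposition}\label{prop:halve}
Every $W$ has a subspace $W'$ with
\[
m(W')\le\tfrac12m(W)\qquad\text{and}\qquad\dim W-\dim W'\le Cm(W).
\]
\end{proposition}

\begin{proof}
Write $I=I_W$, $I^j=\cH^j(I)$ and $m=m(W)$. The kernel $K$ of $W\otimes\cO_X\to I$ is a sheaf in $\cT_{-\epsilon}$, and there is an exact sequence of sheaves
\begin{equation}\label{eq:K}
0\to I^{-1}\to K\to W\otimes\cO_X\to I^0\to0 .
\end{equation}
In particular $K$ is torsion-free.

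\smallskip
\textbf{Step 1.} \emph{The numbers $r(I^j)$, $|d(I^j)|$ and $e(I)$ are at most $Cm$.}

We have $m=d_{-\epsilon}(I^0)-d_{-\epsilon}(I^{-1})$. The sheaf $I^0$ is globally generated, so $d(I^0)\ge0$. The sheaf $I^{-1}\subset\cH^{-1}(E)$ has slopes at most $-2\epsilon$. This bounds the ranks and degrees.

The class $\ch_1(I^0)$ is effective or zero by Lemma~\ref{lem:trivial}, so its norm is at most $Cm$. Each step $U$ of the HN filtration of $I^{-1}$ gives a subobject $U[1]\subset E$, so $\ell(U)\ge0$ by Lemma~\ref{lem:wall}(c). Lemma~\ref{lem:abel}(a) then gives $\|\ch_1(I^{-1})\|\le Cm$. Finally $\ell(I)\le0$, and $e-\ell$ is linear in $r$ and $\ch_1$. Hence $e(I)\le Cm$.

\smallskip
\textbf{Step 2.} \emph{All HN slopes of $K$ are negative.}

Let $N\subset K$ be a subsheaf with $d(N)\ge0$. Its image in $W\otimes\cO_X$ has degree at most zero, and $N\cap I^{-1}$ has negative degree unless it vanishes. So $N$ embeds in $W\otimes\cO_X$. Take $W_0$ as in Lemma~\ref{lem:trivial}. The map $W_0\otimes\cO_X\to E$ kills $N$, so it factors through a sheaf supported in codimension at least two. It is zero by Lemma~\ref{lem:wall}(b). Hence $W_0=0$ and $N=0$.

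\smallskip
\textbf{Step 3.} \emph{The factors of small slope have small degree.}

The dual sheaf $Q=\mathcal Hom(K,\cO_X)$ has slopes in $(0,\epsilon)$. It satisfies
\[
r(Q)=\dim W-r(I),\qquad d(Q)=d(I),\qquad e(Q)\ge e(K)=-e(I).
\]
The kernel of $W^*\to H^0(Q)$ is $\Hom(I^0,\cO_X)$. If it has dimension $p$, then $I^0$ surjects onto $\cO_X^{\oplus p}$, so $p\le r(I^0)$. Hence $r(Q)-h^0(Q)\le r(I^{-1})$.

Let $K'\subset K$ be the largest step of the HN filtration with slopes at least $-\delta$. By Corollary~\ref{cor:small} and Step 1,
\begin{equation}\label{eq:Ksmall}
|d(K')|=d(Q_\delta)\le C\delta^{\frac1{2n+1}}m,\qquad r(K/K')\le\frac{d(I)}\delta\le\frac{Cm}\delta .
\end{equation}

\smallskip
\textbf{Step 4.} \emph{Construction of $W'$.}

Let $W'\subset W$ be the smallest subspace such that $K'$ maps into $W'\otimes\cO_X$. Then $W'^*$ embeds in $\Hom(K',\cO_X)$. Corollary~\ref{cor:small} and \eqref{eq:K} give
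\[
r(K')-r(I^{-1})\le\dim W'\le r(K')+C|d(K')|.
\]
The lower bound yields $\dim W-\dim W'\le r(K/K')+r(I^0)\le C(1+\delta^{-1})m$.

Since $K/K'\in\cT_{-\epsilon}$, the map $K'\to W'\otimes\cO_X$ is injective in $\cA_{-\epsilon}$. Its composite with $W'\otimes\cO_X\to E$ is zero. So $I_{W'}$ is a quotient of its cokernel, and
\[
m(W')\le\epsilon\bigl(\dim W'-r(K')\bigr)+|d(K')|\le C\delta^{\frac1{2n+1}}m .
\]
This constant $C$ does not depend on $\delta$. Fix $\delta$ so that the right side is at most $m/2$.
\end{proof}

\subsection{Maps to the shifted structure sheaf}
We now work in $\cA_\epsilon$, which contains $E$ and $\cO_X[1]$. For $W\subset\Hom(E,\cO_X[1])$, let $I_W$ be the image of $E\to W^*\otimes\cO_X[1]$, and put $m(W)=d_\epsilon(I_W)$.

\begin{proposition}\label{prop:halve2}
The conclusion of Proposition~\ref{prop:halve} holds in this setting. Moreover, $m(W)=0$ only if $W=0$.
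\end{proposition}

\begin{proof}
With $I$, $I^j$ and $m$ as before, the cokernel of $I\to W^*\otimes\cO_X[1]$ is $Q[1]$ for a sheaf $Q\in\cF_\epsilon$. We have an exact sequence
\[
0\to I^{-1}\to W^*\otimes\cO_X\to Q\to I^0\to0 .
\]
Here $-\ch_1(I^{-1})$ is effective or zero, and $I^0$ is a quotient of $\cH^0(E)$, with slopes at least $2\epsilon$. So $r(I^j)$ and $|d(I^j)|$ are at most $Cm$. Every quotient of $E$ in $\cA_\epsilon$ has $\ell\ge0$ by Lemma~\ref{lem:wall}(c). Thus Lemma~\ref{lem:abel}(b) applies to $I^0$, and $\|\ch_1(I)\|\le Cm$. From $\ell(I)\ge0$ we get $e(Q)=e(I)\ge-Cm$.

We claim that the slopes of $Q$ are positive. Let $Q_0$ be a torsion-free quotient with $d(Q_0)\le0$, and let $N\subset Q_0$ be the image of $W^*\otimes\cO_X$. Then $d(N)\ge0$, and $Q_0/N$ is a quotient of $I^0$. It follows that $d(N)=0$ and that $Q_0/N$ is supported in codimension at least two. Lemma~\ref{lem:trivial}, applied to the saturated subsheaf $\ker(W^*\otimes\cO_X\to N)$, gives $N=W_0^*\otimes\cO_X$ for a subspace $W_0\subset W$. As $N$ is reflexive, $N=Q_0$. So the projection $W^*\otimes\cO_X\to W_0^*\otimes\cO_X$ factors through $Q$, and $E\to W_0^*\otimes\cO_X[1]$ is zero. Hence $W_0=0$ and $Q_0=0$, proving the claim. If $m=0$, then $I^{-1}=0$ and $d(Q)=0$, so $Q=0$ and $W=0$.

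We have $r(Q)=\dim W+r(I)$ and $h^0(Q)\ge\dim W-r(I^{-1})$, so $r(Q)-h^0(Q)\le r(I^0)$. Corollary~\ref{cor:small} gives
\[
d(Q_\delta)\le C\delta^{\frac1{2n+1}}m,\qquad r(Q)-r(Q_\delta)\le Cm/\delta .
\]
Define $W'\subset W$ by letting $W'^*$ be the image of $W^*$ in $H^0(Q_\delta)$. Then
\[
r(Q_\delta)-r(I^0)\le\dim W'\le r(Q_\delta)+Cd(Q_\delta).
\]
The lower bound gives $\dim W-\dim W'\le C(1+\delta^{-1})m$. The map $W'^*\otimes\cO_X[1]\to Q_\delta[1]$ is surjective in $\cA_\epsilon$, and $I_{W'}$ lies in its kernel. Hence
\[
m(W')\le\epsilon\bigl(\dim W'-r(Q_\delta)\bigr)+d(Q_\delta)\le C\delta^{\frac1{2n+1}}m ,
\]
and we choose $\delta$ as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clifford}]
Let $W_0$ be either of the two Hom spaces. Applying the relevant proposition repeatedly gives a chain $W_0\supset W_1\supset\cdots$ with
\[
m(W_i)\le2^{1-i}d_\beta(E),\qquad\dim W_i-\dim W_{i+1}\le Cm(W_i).
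\]
The chain is eventually constant, at a subspace with $m=0$. This subspace is zero, by Lemma~\ref{lem:wall}(c) in the first case and by Proposition~\ref{prop:halve2} in the second. Summing gives $\dim W_0\le4Cd_\beta(E)$.

All constants used are locally uniform in $(\alpha,B)$. If $B=\beta\omega$, then $e-\ell$ is linear in $r$ and $d$ alone. In that case \eqref{eq:effective} and Lemma~\ref{lem:abel} are not needed, and $X$ enters only through the constants of Theorem~\ref{thm:HE}.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

From now on $n=3$.

\begin{proposition}\label{prop:chi}
Let $B\in H^{1,1}(X,\RR)$ and $\alpha>\max\{|\mu(B)|,|\mu(B-K_X)|\}$. Every $\nu_{\alpha,B}$-semistable object $E$ of slope zero satisfies $\chi(E)\le Cd_\beta(E)$, where $C$ is locally uniform in $(\alpha,B)$.
\end{proposition}

\begin{proof}
We have $H^i(X,E)=0$ unless $-1\le i\le3$. By Serre duality,
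\[
\chi(E)\le h^0(E)+h^2(E)=\dim\Hom(\cO_X,E)+\dim\Hom(E(-K_X),\cO_X[1]).
\]
The object $E(-K_X)$ is $\nu_{\alpha,B-K_X}$-semistable of slope zero, and $\ch^{B-K_X}(E(-K_X))=\ch^B(E)$. Apply Theorem~\ref{thm:clifford} to each term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replacing $(E,B)$ by $(E\otimes L,B+c_1(L))$, for a line bundle $L$, changes neither the hypothesis nor the conclusion. So we may assume that $B_0$ lies in a fixed compact set $\Omega\subset\NS(X)_\RR$.

Choose finitely many line bundles $L_i$ whose classes have $\frac12K_X-\Omega$ in their convex hull. Put
\[
\alpha_0=1+\max_{i,\ B_0\in\Omega}\bigl\{|\mu(B_0+L_i)|,\ |\mu(B_0+L_i-K_X)|\bigr\}.
\]
The parameters $(\alpha,B+L_i)$ then range over a compact subset of the domain of Proposition~\ref{prop:chi}. Hence $\chi(E\otimes L_i)\le Cd_\beta(E)$ for all $i$, with $C=C(X,\omega,\alpha_1)$.

Write $\frac12K_X-B_0=\sum p_ic_1(L_i)$ with $p_i\ge0$ and $\sum p_i=1$. By Riemann--Roch, $\chi(E\otimes L_i)$ equals $\ch_3(E)+(L_i-\frac12K_X).\ch_2(E)$ plus a linear form in $r(E)$ and $\ch_1(E)$. Therefore
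\[
\ch_3^B(E)=\sum_ip_i\chi(E\otimes L_i)-s\,\omega.\ch_2(E)+f\bigl(r(E),\ch_1(E)\bigr),
\]
where $f$ is a linear form with bounded coefficients. Since $\ell(E)=0$, Corollary~\ref{cor:support} bounds the last two terms by $Cd_\beta(E)$.
\end{proof}

\section{Applications}\label{sec:stab}

\subsection{Ricci-flat threefolds}

\begin{proof}[Proof of Corollary~\ref{cor:CY}]
Here $K_X$ has zero real Chern class, so $\chi(E)=\ch_3(E)+\frac1{12}c_2(X).\ch_1(E)$. In the proof of Proposition~\ref{prop:chi}, both uses of Theorem~\ref{thm:clifford} have $B=0$. So every $\alpha>0$ is allowed, and the constant depends only on $\alpha$ and $D$.
\end{proof}

\subsection{The second tilt}
For the rest of the paper we keep the hypotheses of Theorem~\ref{thm:stab}. Chern characters of objects of $\Db(X)$ are Hodge classes with bounded denominators. So $v=(\ch_0,\ch_1,\omega.\ch_2,\ch_3^B)$ takes values in a lattice, $Z$ factors through $v$, and $\ell$ has discrete image. The function $d_\beta$ need not have discrete image, so the next proposition needs a proof.

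\begin{proposition}\label{prop:tiltHN}
Every object of $\cA_\beta$ has an HN filtration with respect to $\nu_{\alpha,B}$.
\end{proposition}

\begin{proof}
Let $E\in\cA_\beta$.

\smallskip
\textbf{Step 1.} \emph{An increasing chain of subobjects $A_i\subset E$ with $d_\beta(A_i)=0$ stabilizes.}

The subsheaves $\cH^{-1}(A_i)\subset\cH^{-1}(E)$ stabilize. After dividing by their shift, we may assume that the $A_i$ are sheaves of dimension at most one. Their images in $\cH^0(E)$ stabilize. The kernel of $A_i\to\cH^0(E)$ is $\cH^{-1}(E/A_i)/\cH^{-1}(E)$. The sheaves $\cH^{-1}(E/A_i)$ form an increasing chain in the double dual of $\cH^{-1}(E)$, so they stabilize too.

\smallskip
\textbf{Step 2.} \emph{The function $e$ is bounded above on the subsheaves of a fixed torsion sheaf $T$.}

Call $T$ bad if this fails. If $T$ is bad and $T'\subset T$, then $T'$ or $T/T'$ is bad. By Noetherianity, a bad sheaf has a bad quotient $T$ with no proper bad quotient. Every nonzero subsheaf of this $T$ is bad. Choose one, $T'$, with $d(T')$ minimal; only finitely many degrees occur. For $0\ne N\subset T'$ the quotient $T'/N$ has dimension at most one, so $e(N)\le e(T')$. Thus $T'$ is not bad, a contradiction.

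\smallskip
\textbf{Step 3.} \emph{For each $M$, the subobjects $A\subset E$ with $\ell(A)\ge-M$ have finitely many values of $(r,\ch_1,e)$.}

Let $J$ be the image of $\cH^0(A)\to\cH^0(E)$, with torsion subsheaf $J_0$. Then
\[
[A]=[J_0]+[J/J_0]+[\cH^{-1}(E/A)]-[\cH^{-1}(E)].
\]
The class $\ch_1(J_0)$ lies in a finite set, and $\ell(J_0)$ is bounded above by Step 2. Let $r_j,y_j,\eta_j$ be the invariants, as in Lemma~\ref{lem:abel}, of the HN factors of $J/J_0$ and $\cH^{-1}(E/A)$. Then $\sum r_jy_j\le2d_\beta(E)$, so $\sum r_jy_j^2$ is bounded. By \eqref{eq:BG},
\[
2\ell(A)\le C_E-\sum_jr_j(\alpha^2+|\eta_j|^2)
\]
for a constant $C_E$ depending on $E$. Hence $r(A)$, $\ch_1(A)$ and $\ell(A)$ are bounded. So is $e(A)$, and the three invariants $r,\ch_1,e$ lie in a lattice.

\smallskip
\textbf{Step 4.} By Step 1 we may divide $E$ by its largest subobject with $d_\beta=0$, and so assume that it has none. By Step 3 there is a nonzero subobject $E_1$ of largest slope, with $d_\beta(E_1)$ largest among those. By Step 1 we may take it maximal with these properties. Then $E_1$ is semistable, and all nonzero subobjects of $E/E_1$ have smaller slope. Repeating the construction gives $E_1\subset E_2\subset\cdots$. The numbers $d_\beta(E_i)$ increase strictly, and $\nu_{\alpha,B}(E_i)\ge\nu_{\alpha,B}(E)$ gives $\ell(E_i)\ge-|\ell(E)|$. The process stops by Step 3.
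\end{proof}

Let $\cT'\subset\cA_\beta$ consist of the objects whose HN slopes are positive or $+\infty$, and $\cF'$ of those whose HN slopes are at most zero. The double-tilted heart is $\cB=\langle\cF'[1],\cT'\rangle$. Every $E\in\cB$ fits in an exact sequence
\[
0\to E^-[1]\to E\to E^+\to0,\qquad E^-\in\cF',\quad E^+\in\cT'.
\]
We have $\ell(E)\ge0$. By \eqref{eq:infinite}, equality holds exactly when $E^+$ is a sheaf of finite length and $E^-$ is zero or semistable of slope zero.

\subsection{Stability conditions}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Let $G$ be $\nu_{\alpha,B}$-semistable of slope $\nu$ with $|\nu|\le1$. By Lemma~\ref{lem:wall}, Theorem~\ref{thm:main} applies to $G$ at $(\sqrt{\alpha^2+\nu^2},B+\nu\omega)$. The difference $\ch_3^{B+\nu\omega}-\ch_3^B$ is linear in $r,\ch_1,e$. So Corollary~\ref{cor:support} gives a constant $a_0$ with $\ch_3^B(G)\le a_0d_\beta(G)$. Take $a\geq a_0+1$. Then
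\begin{equation}\label{eq:positive}
\Re Z(G)\ge d_\beta(G)\qquad\text{if all HN slopes of $G\in\cA_\beta$ lie in $[-1,1]$}.
\end{equation}
By the description of the objects with $\ell=0$, the charge $Z$ is a stability function on $\cB$.

\smallskip
\textbf{Step 1.} \emph{The finite length sheaves that are subobjects of a given $E\in\cB$ have bounded length.}

Write $(-)^\vee$ for the derived dual. For $G\in\cA_\beta$, the sheaf $\cH^{-1}(G)$ is torsion-free. Hence $\cH^j(G^\vee)$ vanishes for $j>3$, has finite length for $j=3$, and has dimension at most one for $j=2$.

No sheaf of dimension at most one has a nonzero map to $E^-$, by Lemma~\ref{lem:wall}(b). A surjection $\cH^3((E^-)^\vee)\to\cO_x$ would dualize to such a map, so this sheaf is zero. A pure one-dimensional quotient $T$ of $\cH^2((E^-)^\vee)$ would then give a nonzero map from the sheaf $T^\vee[2]$ to $E^-$. So $\cH^2((E^-)^\vee)$ has finite length.

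It follows that $\cH^j(E^\vee)=0$ for $j>3$ and that $\cH^3(E^\vee)$ has finite length. For $T$ of finite length we get $\Hom(T,E)=\Hom(\cH^3(E^\vee),T^\vee[3])$. A monomorphism $T\to E$ in $\cB$ does not factor through a proper quotient of $T$, so it corresponds to a surjection. This bounds the length of $T$.

\smallskip
\textbf{Step 2.} \emph{HN filtrations exist.}

Since $\ell$ is discrete, it suffices to show that $\cB$ is Noetherian \cite[Proposition 4.10]{MS}. Let $A_i\subset E$ be an increasing chain. The numbers $\ell(A_i)$ stabilize, so after passing to a quotient we may assume $\ell(A_i)=0$.

Each quotient $A_{i+1}^-/A_i^-$ in $\cA_\beta$ embeds in $(A_{i+1}/A_i)^-$, so it is zero or semistable of slope zero. Nonzero objects of this kind have $d_\beta\ge c>0$, by Lemma~\ref{lem:wall}(a) and \eqref{eq:effective}. As $d_\beta(A_i^-)\le d_\beta(E^-)$, the $A_i^-$ stabilize. After dividing by $A_i^-[1]$, the $A_i$ are sheaves of finite length. A strict inclusion increases their length, because $Z$ is a stability function. They stabilize by Step 1.

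\smallskip
\textbf{Step 3.} \emph{The support property holds.}

Let $E\in\cB$ be $Z$-semistable. Every subobject $A$ and every quotient $R$ satisfy
\[
\Re Z(A)\ge-|Z(E)|,\qquad\Re Z(R)\le|Z(E)|.
\]
If $\ell(E)>0$, this follows by comparing phases, since $\ell(A)$ and $\ell(R)$ lie in $[0,\ell(E)]$. If $\ell(E)=0$, all the charges involved are real and nonpositive.

Let $G^-\subset E^-$ be the part of the HN filtration with slopes in $[-1,0]$, and let $G^+$ be the quotient of $E^+$ with slopes in $(0,1]$. Then $G^-[1]$ is a subobject of $E$ in $\cB$, and $G^+$ is a quotient. By \eqref{eq:positive}, $d_\beta(G^\pm)\le|Z(E)|$. Every other HN factor of $E^\pm$ has $d_\beta\le|\ell|$. The sum of $|\ell|$ over all HN factors of $E^\pm$ is $\ell(E)$. So the sum of $d_\beta+|\ell|$ over these factors is at most $4|Z(E)|$.

Corollary~\ref{cor:support} now bounds $r(E)$, $\ch_1(E)$ and $e(E)$ by $C|Z(E)|$. The real part of $Z$ then bounds $\ch_3^B(E)$. Hence $\|v(E)\|\le C|Z(E)|$.

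\smallskip
\textbf{Step 4.} \emph{Skyscraper sheaves are simple in $\cB$.}

A subobject $A\subset\cO_x$ has $\ell(A)=0$ and $A^-=0$, so it is a sheaf of finite length. The object $(\cO_x/A)^-\in\cF'$ embeds in $A$ in $\cA_\beta$, so it has $d_\beta=0$ and vanishes. Thus $A$ is a subsheaf of $\cO_x$. As $Z(\cO_x)=-1$, the sheaf $\cO_x$ is stable of phase $1$.
\end{proof}

\end{document}
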